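\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Remarks}[equation]{Remarks}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathfrak M}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\z}{\mathfrak z}
\newcommand{\B}{\mathcal B}
\newcommand{\ds}{/\!\!/}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
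\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator*{\Av}{Av}

\title{Higgs Branches and Branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The intersection cohomology of a quiver variety, and its branching under partial resolutions, can be read off from a symplectic resolution. Such a resolution usually does not exist when the gauge group is not a product of general linear groups. For the symplectic quotient of an arbitrary representation of an arbitrary reductive group, we determine the intersection Betti numbers, the stalks of the intersection complex and the branching multiplicities. They are given by a finite recursion starting from an explicit sum over nilpotent orbits, and for large representations by a closed formula of Weyl--Kac type. In particular, this determines the intersection cohomology of the Uhlenbeck spaces of orthogonal and symplectic instantons on $\mathbb R^4/\Gamma$ for nonabelian $\Gamma$.
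\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Na-branch} Nakajima studied the morphisms $\M_\zeta\to\M_{\zeta^\bullet}\to\M_0$ between quiver varieties with different stability parameters. He showed that the direct image of the intersection cohomology (IC) complex of $\M_{\zeta^\bullet}$ decomposes according to the restriction of an integrable representation to a Levi subalgebra. For a graph of affine type, $\M_0$ is the Uhlenbeck space of $\operatorname{SU}(l)$-instantons on $\mathbb R^4/\Gamma$, where $\Gamma\subset\operatorname{SU}(2)$ is any finite subgroup. When $\Gamma$ is cyclic, his theorem confirms in type $A$ a conjecture of Braverman and Finkelberg, which belongs to their geometric Satake correspondence for affine Kac--Moody groups \cite{BF}.

Thus the theory of quiver varieties treats one series of structure groups and every $\Gamma$, while \cite{BF} concerns every structure group and one series of groups $\Gamma$. Neither covers orthogonal or symplectic instantons with nonabelian $\Gamma$. Their moduli spaces are still symplectic quotients of vector spaces, but the gauge group has orthogonal and symplectic factors. It has too few characters to produce a smooth $\M_\zeta$, on which the arguments of \cite{Na-branch} rest.

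In this paper we consider an arbitrary symplectic representation $\bM$ of an arbitrary complex reductive group $K$. The quotient $\M_0=\mu^{-1}(0)\ds K^\circ$ is called the \emph{Higgs branch}. A character $\zeta$ of $K$ gives a projective morphism $\pi\colon\M_\zeta\to\M_0$. Our results are as follows.
\begin{itemize}
\item We give an explicit polynomial $B(K,\bM)$ which takes the place of the Poincar\'e polynomial of the missing resolution (Theorem~\ref{thm:count}).
\item We determine from it the intersection Betti numbers of $\M_\zeta$, the stalks of its IC complex, and the decomposition of the direct image under $\pi$, including the local systems that occur (Theorem~\ref{thm:main}).
\item We prove an identity which plays the role of the Weyl--Kac formula (Theorem~\ref{thm:WK}). It gives the intersection Betti numbers in closed form when $\bM$ is large.
\end{itemize}
The application to instantons is Theorem~\ref{thm:inst}.

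Intersection Betti numbers of Higgs branches were known for quiver varieties by the work of Nakajima \cite{Na-qaff} and Hausel \cite{Hausel} (see also \cite{DHS}), and for tori by Proudfoot and Webster \cite{PW}. For nilpotent orbit closures of classical groups they are given by the Lusztig--Shoji algorithm \cite{Shoji}. Quiver descriptions of orthogonal and symplectic instantons are studied in \cite{Li,Na-classical}.

Our argument combines three ideas due to others. The first is the BPS sheaf and its decomposition theorem, proved by Bu--Davison--Ib\'a\~nez N\'u\~nez--Kinjo--P\u adurariu \cite{BDIKP}, Hennecart \cite{Hen} and Hennecart--Kinjo \cite{HK}. This is the deep input, and we quote it. The second is Hausel's count of points on a moment map fiber by the Fourier transform \cite{Hausel}, which for quivers leads to Hua's formula \cite{Hua}. The third is the extraction of IC stalks from a semisimple perverse sheaf, as in \cite{BM,Na-qaff}.

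The result falls short of a full analog of \cite{Na-branch} in two ways. We compute the multiplicities, but we do not identify them with multiplicities in representations of a Lie algebra, and for general instanton spaces our answer is a recursion rather than a closed formula. Moreover, instantons for exceptional structure groups have no known description as symplectic quotients of vector spaces, and they are not treated.

\section{Partial resolutions}

\subsection{Higgs branches}

A \emph{datum} $(K,\bM)$ consists of a complex reductive group $K$, possibly disconnected, and a finite dimensional representation $\bM$ with an invariant symplectic form $\omega$. Let $K^\circ$ be the identity component, $\kk$ its Lie algebra, and $A=K/K^\circ$. The moment map is given by $\langle\mu(m),x\rangle=\frac12\omega(xm,m)$. For a character $\zeta$ of $K$ we put
\[
 \M_\zeta\equiv\M_\zeta(K,\bM)=\mu^{-1}(0)^{\zeta\text{-ss}}\ds K^\circ,
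 \qquad d=\tfrac12\dim\bM-\dim K .
\]
We divide by $K^\circ$ only and keep the action of $A$, since the recursion needs it. The intersection cohomology of the quotient by $K$ is the $A$-invariant part.

Let $\M^{\mathrm s}_\zeta$ be the open subset of closed orbits with finite stabilizer. It is either empty or an orbifold of pure dimension $2d$. We write $IC(\M_\zeta)$ and $IH^*(\M_\zeta)$ for the IC complex and the intersection cohomology of the closure of $\M^{\mathrm s}_\zeta$, with rational coefficients. We want to compute
\[
 P_\zeta(K,\bM)(a)=\sum_k(-1)^k\tr\bigl(a\mid IH^{k}(\M_\zeta)\bigr)\,q^{d-k/2}
 \qquad(a\in A).
\]
The symbol $\Av$ denotes the average over a finite set.

\subsection{Strata}\label{subsec:strata}

Let $\mathcal H_\zeta$ be the finite set of $K^\circ$-conjugacy classes of identity components of stabilizers of closed orbits in $\mu^{-1}(0)^{\zeta\text{-ss}}$. For a representative $H$, let $S_H\subset\M_\zeta$ be the corresponding stratum. Thus $S_1=\M^{\mathrm s}_\zeta$. Write $N(H)$ for the normalizer of $H$ in $K$, and put
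\[
 K_H=N(H)/H,\qquad W_H=(N(H)\cap K^\circ)/N(H)^\circ,\qquad
 d_H=\tfrac12\dim\bM^H-\dim K_H .
\]
The character $\zeta$ is trivial on $H$, and the restriction of $\mu$ to $\bM^H$ is the moment map of the datum $(K_H,\bM^H)$. By Luna's theorem \cite{Luna} the natural morphism
\[
 \kappa_H\colon\M_\zeta(K_H,\bM^H)\to\M_\zeta(K,\bM)
\]
is finite, and a semistable point of $\bM^H$ has closed $K$-orbit if and only if it has closed $K_H$-orbit. Let $\widetilde S_H\subset\M^{\mathrm s}_\zeta(K_H,\bM^H)$ be the open subset where the identity component of the stabilizer in $K$ is exactly $H$. Then $\kappa_H$ identifies $\widetilde S_H/W_H$ with $S_H$. We define
\[
 P_H(g)=\sum_k(-1)^k\tr\bigl(g\mid IH^k(\text{closure of }\widetilde S_H)\bigr)\,q^{d_H-k/2}
 \qquad(g\in\pi_0N(H)).
\]
In particular $P_1=P_\zeta(K,\bM)$.

\subsection{Local structure}\label{subsec:local}

Let $m$ represent a point of $\widetilde S_H$, and let $\widehat H$ be its stabilizer in $K^\circ$. Write $(\kk m)^\perp/\kk m=T_m\oplus\bN_m$, where $T_m$ is the $H$-fixed part. The symplectic slice theorem (see \cite{Losev}, and \cite[\S2.7]{Na-branch} for quivers) identifies a neighborhood of this point in $\M_\zeta$ with a neighborhood of the origin in
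\begin{equation}\label{eq:slice}
 \bigl(T_m\times\M_0(H,\bN_m)\bigr)\big/(\widehat H/H).
\end{equation}
The identification holds for the quotient stacks as well, and it is compatible with partial resolutions.

Put $\mathfrak q=\kk/\operatorname{Lie}N(H)$. We have an isomorphism of symplectic $H$-modules
\begin{equation}\label{eq:stab}
 \bN_m\oplus\mathfrak q\oplus\mathfrak q^*\cong\bM/\bM^H .
\end{equation}
Hence the isomorphism class $\bN_H$ of $\bN_m$ does not depend on $m$. Let $\Aut(H,\bN_H)$ be the group of compatible pairs consisting of an automorphism of $H$ and a symplectic automorphism of $\bN_H$.

\begin{Lemma}\label{lem:orient}
The sets of connected components of the spaces of symplectic $H$-isomorphisms $\bN_m\to\bN_H$ form a constant family over $\widetilde S_H$. The group $N(H)$ acts on this family through a homomorphism $\pi_0N(H)\to\pi_0\Aut(H,\bN_H)$, which is determined by the $N(H)$-modules $\bM$ and $\mathfrak q$.
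\end{Lemma}

\begin{proof}
Keep in \eqref{eq:stab} only the isotypic components which occur in $\bN_H$, and write the result as $\bN_m\oplus\mathfrak q'\oplus\mathfrak q'^*\cong\bM'$. The spaces $\mathfrak q'$ and $\bM'$ are $N(H)$-modules independent of $m$. The isomorphism depends only on an $H$-invariant isotropic complement to $(\mathfrak q'm)^\perp$, and these complements form an affine space.

The centralizer of $H$ in $\Sp(\bN_H)$ is a product of classical groups acting on nonzero multiplicity spaces. Since $\Or(n)\to\Or(n+2k)$ is bijective on $\pi_0$ for $n\ge1$, adding $\mathfrak q'\oplus\mathfrak q'^*$ does not change the set of connected components. Our set is therefore canonically the set of components of the space of isomorphisms $\bM'\to\bN_H\oplus\mathfrak q'\oplus\mathfrak q'^*$, which does not involve $m$. Both assertions follow.
\end{proof}

\subsection{Flats}

Fix a maximal torus $T\subset K^\circ$ with Lie algebra $\ft$ and Weyl group $W$. The group $\widehat W=N_K(T)/T$ is an extension of $A$ by $W$. A \emph{flat} is a subspace $\z\subset\ft$ which is an intersection of kernels of weights of $\bM\oplus\kk$. The space $\ft$ itself is a flat. If $Z$ is the torus with Lie algebra $\z$ and $K_\z=N_K(Z)/Z$, then $(K_\z,\bM^\z)$ is a datum. Its flats correspond to the flats containing $\z$.

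The weights of $\bM$ which do not vanish on $\z$, counted with multiplicity, come in pairs $\pm\chi$. Choose one from each pair, and let $\Pi_\z$ be the product of their restrictions to $\z$. An element $w\in\widehat W$ preserving $\z$ multiplies $\Pi_\z$ by a sign $\varepsilon_\z(w)$. For a collection of functions $f_\z$ on the stabilizers of the flats, we use the abbreviation
\[
 \langle f_\z\rangle(a)=\Av_{w\in\widehat W,\ w\mapsto a}\ \sum_{\z:\,w\z=\z}\varepsilon_\z(w)f_\z(w)
 \qquad(a\in A).
\]
We also put $\Delta_\z(w)=\det(q-w\mid\z)$. For $\z'\subset\z$, both $\varepsilon_\z$ and $\Delta_\z$ are the products of the corresponding quantities for $\z'$ and for the flat $\z/\z'$ of $(K_{\z'},\bM^{\z'})$. Consequently an iterated bracket is a single bracket summed over pairs $\z'\subset\z$. We refer to this as \emph{transitivity}.

\section{BPS sheaves}

Let $X_\zeta=(\bM\times\kk)^{\zeta\text{-ss}}\ds K^\circ$, and let $p_\zeta$ be the morphism from the quotient stack to $X_\zeta$. Let $IC(X_\zeta)$ be the IC complex if there is a stable point, and $0$ otherwise. The function $f(m,x)=\langle\mu(m),x\rangle$ descends to $X_\zeta$. The \emph{BPS sheaf} is the perverse sheaf of vanishing cycles
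\[
 \B_\zeta\equiv\B_\zeta(K,\bM)=\varphi_f\,IC(X_\zeta).
\]
We recall the results that we need.

\begin{Theorem}[\cite{Kinjo,BDIKP,Hen,HK}]\label{thm:BPS}
\textup{(1)} The direct image of the constant sheaf from a smooth quotient stack to its good moduli space is pure. For $\bM\times\kk$, the complex $p_{\zeta*}\Q[\dim\bM]$ lies in nonnegative perverse degrees, and its perverse cohomology in degree $0$ is $IC(X_\zeta)$.

\textup{(2)} The sheaf $\B_\zeta$ is supported on $\M_\zeta=\{x=0,\ \mu=0\}$ and underlies a pure Hodge module. It depends only on the symplectic quotient stack and is local on $\M_\zeta$. In the chart \eqref{eq:slice} it is the $\widehat H/H$-invariant part of $\Q_{T_m}[\dim T_m]\boxtimes\B_0(H,\bN_m)$.

\textup{(3)} Let $p\colon[\mu^{-1}(0)/K^\circ]\to\M_0$ and $\iota_\z\colon\M_0(K_\z,\bM^\z)\to\M_0$ be the natural morphisms, and let $\mathbb D$ be the dualizing complex. Then there is an $A$-equivariant isomorphism of pure complexes
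\[
 p_*\mathbb D[-2d]\cong
 \Bigl(\bigoplus_\z\iota_{\z*}\B_0(K_\z,\bM^\z)\otimes H^*(BZ)\otimes\varepsilon_\z\Bigr)^W .
\]
\end{Theorem}

We normalize Tate twists so that these complexes have weight $0$. The next proposition says that $\B_\zeta$ behaves like the direct image of the constant sheaf from a resolution.

\begin{Proposition}\label{prop:push}
We have $\pi_*\B_\zeta\cong\B_0$.
\end{Proposition}

\begin{proof}
Vanishing cycles commute with proper direct images. So it is enough to prove $g_*IC(X_\zeta)=IC(X_0)$ for the projective morphism $g\colon X_\zeta\to X_0$.

A general point $(m,x)$ has closed orbit, because $x$ is regular semisimple and the set of weights of $\bM$ is symmetric. If its stabilizer is infinite, both sides vanish. Otherwise $g$ is birational.

Consider the Kempf--Ness stratification of $\bM\times\kk$ defined by $\zeta$. The quotient stack of each stratum retracts onto that of a semistable locus for a Levi subgroup, whose good moduli space is projective over $X_0$. By Theorem~\ref{thm:BPS}(1), all terms of the Gysin triangles have pure direct images on $X_0$, and hence the triangles split. It follows that $g_*p_{\zeta*}\Q$ is a direct summand of $p_{0*}\Q$.

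Therefore $g_*IC(X_\zeta)$ lies in nonnegative perverse degrees, and its part of degree $0$ is a summand of $IC(X_0)$. Since it is self-dual and nonzero, it equals $IC(X_0)$.
\end{proof}

Scaling contracts $\M_0$ to the origin. Hence $H^j(\M_0,\B_0)$ is the $j$th cohomology of the stalk at the origin, and it is pure of weight $j$. We put
\[
 B(K,\bM)(a)=\sum_j(-1)^j\tr\bigl(a\mid H^j(\M_0,\B_0)\bigr)\,q^{-j/2},
 \qquad B_\z=B(K_\z,\bM^\z).
\]

\section{Counting points}

\subsection{A sum over nilpotent orbits}

Let $n\in\kk$ be nilpotent, and let $\Ker n$ be its kernel on $\bM$. Let $R_n$ be the centralizer in $K$ of an $\mathfrak{sl}_2$-triple containing $n$. Choose a maximal torus $T_n$ of $R_n$, with Lie algebra $\ft_n$, and put $\widehat W_n=N_{R_n}(T_n)/T_n$.

The quadratic form $\omega(nm,m)$ is nondegenerate on $\bM/\Ker n$. Since $R_n$ preserves it and has determinant $1$ on $\bM$, the character $\det(\,\cdot\mid\Ker n)$ takes the values $\pm1$ and descends to $\widehat W_n$. We define
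\begin{equation}\label{eq:r}
 r(K,\bM)(a)=\sum_n q^{\frac12\dim\Ker n-\dim Z_K(n)}
 \Av_{w\in\widehat W_n,\ w\mapsto a}\frac{\det(w\mid\Ker n)}{\det(1-q^{-1}w\mid\ft_n)},
\end{equation}
where $n$ runs over the nilpotent $K^\circ$-orbits fixed by $a$. We write $r_\z=r(K_\z,\bM^\z)$.

The terms with $\dim\Ker n$ odd vanish. Indeed, the number of Jordan blocks of odd size on $\bM$ is even. So the image of $-1\in\SL_2$, which is central in $R_n$, has determinant $(-1)^{\dim\Ker n}$ on $\Ker n$. Thus \eqref{eq:r} is a rational function of $q$.

For $w\in\widehat W$, let $\mathfrak m_\z(w)$ be the M\"obius function from $0$ to $\z$ in the poset of $w$-stable flats. We set $\mathfrak m_\z=0$ if $0$ is not a flat.

\begin{Theorem}\label{thm:count}
We have
\begin{equation}\label{eq:B}
 B(K,\bM)=\Bigl\langle\frac{\mathfrak m_\z\,r_\z}{\Delta_\z}\Bigr\rangle,
 \qquad
 r(K,\bM)=\Bigl\langle\frac{B_\z}{\Delta_\z}\Bigr\rangle .
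\end{equation}
Moreover $H^j(\M_0,\B_0)$ vanishes for odd $j$ and is of Tate type for even $j$. In particular, $B(K,\bM)$ is a polynomial in $q$ whose coefficients are characters of $A$.
\end{Theorem}

\subsection{Proof of Theorem \ref{thm:count}}

Represent $a$ by an element of finite order in $N_K(T)$. Spread out all the objects above over a finitely generated subring of $\C$. We enlarge this ring so that the groups and the finitely many quadratic forms $\omega(nm,m)$ are split, and so that the chosen representatives of all component groups are rational. We specialize to a finite field $\F_q$ of large characteristic, and let $F$ be the Frobenius composed with $a$. Put
\[
 Y(a)=q^{-d}\,\frac{\#\mu^{-1}(0)^F}{\#(K^\circ)^F}.
\]
Choose a nontrivial additive character $\psi$ of $\F_q$. Orthogonality of characters gives
\begin{equation}\label{eq:Fourier}
 Y(a)=\frac1{\#(K^\circ)^F}\sum_{x\in\kk^F}\gamma(x),\qquad
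 \gamma(x)=q^{-\frac12\dim\bM}\sum_{m\in\bM^F}\psi\bigl(\tfrac12\omega(xm,m)\bigr).
\end{equation}
Recall that the Gauss sum of a nondegenerate quadratic form of rank $2k$ is $q^k$ if the form is split, and $-q^k$ otherwise.

We first sum over nilpotent $x$. If $\dim\Ker x$ is odd, then $\gamma$ changes sign when $x$ is multiplied by a nonsquare, so these terms cancel. Suppose $\dim\Ker n$ is even. The rational orbits in the orbit of $n$ are obtained by twisting with the components $b$ of $R_n$ lying over $a$. On such an orbit $\gamma$ has the value $q^{\frac12\dim\Ker n}\det(b\mid\Ker n)$. The inverse of the order of the corresponding connected centralizer is $q^{-\dim Z_K(n)}$ times the average of $\det(1-q^{-1}w\mid\ft_n)^{-1}$ over the elements $w\in\widehat W_n$ lying over $b$. Hence the nilpotent elements contribute $r(K,\bM)(a)$ to \eqref{eq:Fourier}.

Now let $x=s+n$ be a Jordan decomposition. For an invariant function $h$ on semisimple elements we have
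\[
 \frac1{\#(K^\circ)^F}\sum_s h(s)
 =\Av_{w\mapsto a}\ \sum_{s\in\ft_w(\F_q)}\frac{h(s)}{\#Z_{K^\circ}(s)(\F_q)},
\]
where $\ft_w$ is the form of $\ft$ twisted by $w$. This holds because centralizers of semisimple elements of $\kk$ are connected, so that rational semisimple orbits correspond to $F$-stable $W$-orbits in $\ft$.

Let $\z$ be the smallest flat containing $s$. Then $Z_{K^\circ}(s)=Z_{K^\circ}(\z)$ and $\bM=\bM^\z\oplus s\bM$. On $s\bM$ the form $\omega(xm,m)$ is nondegenerate, with signed discriminant $\Pi_\z(s)^2$. It is split exactly when $\Pi_\z(s)\in\F_q$, that is, when $\varepsilon_\z(w)=1$. Thus $\gamma(x)$ is $\varepsilon_\z(w)$ times the value $\gamma(n)$ for $\bM^\z$. The twisted form of $Z$ has $\Delta_\z(w)$ rational points. We obtain
\begin{equation}\label{eq:Y1}
 Y=\Bigl\langle\frac{\nu_\z\,r_\z}{\Delta_\z}\Bigr\rangle ,
\end{equation}
where $\nu_\z(w)$ is the number of points of $\z_w(\F_q)$ lying in no smaller flat. These numbers are the polynomials in $q$ determined by
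\begin{equation}\label{eq:nu}
 \sum_{\z'\subset\z,\ w\z'=\z'}\nu_{\z'}(w)=q^{\dim\z}.
\end{equation}

By Theorem~\ref{thm:BPS}(3), the Borel--Moore homology of $[\mu^{-1}(0)/K^\circ]$ is pure. By \eqref{eq:Y1} its weight series, with the trace of $a$ inserted, involves only integral powers of $q$. So it vanishes in odd degrees, and it is of Tate type by Katz's theorem \cite{Katz}. The same follows for its summand $H^*(\M_0,\B_0)$. Taking traces in Theorem~\ref{thm:BPS}(3), we also get
\begin{equation}\label{eq:Y2}
 Y=\Bigl\langle\frac{q^{\dim\z}B_\z}{\Delta_\z}\Bigr\rangle .
\end{equation}

Put $r'(K,\bM)=\langle B_\z/\Delta_\z\rangle$. By transitivity, \eqref{eq:nu} and \eqref{eq:Y2}, the identity \eqref{eq:Y1} also holds with $r'$ in place of $r$. We show $r=r'$ by induction on $\dim K$. If $0$ is a flat, its term in \eqref{eq:Y1} is $r(K,\bM)$, and all other terms involve smaller groups. If the smallest flat $\z$ is nonzero, then $r=r_\z/\Delta_\z$ and $r'=r'_\z/\Delta_\z$. This proves the second formula in \eqref{eq:B}.

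When $0$ is a flat, the first formula follows by transitivity and M\"obius inversion. Otherwise $\bM\times\kk$ has no stable point, and both of its sides vanish. \qed

\section{Branching}

\subsection{Decomposition into IC complexes}

Let $\mathcal F$ be an $A$-equivariant semisimple perverse sheaf on $\M_\zeta$. Suppose that for each $H\in\mathcal H_\zeta$ we have a semisimple perverse sheaf $\mathcal F_H$ on $\M_0(H,\bN_H)$. We call the $\mathcal F_H$ \emph{local models} of $\mathcal F$ if, naturally in the chart \eqref{eq:slice}, $\mathcal F$ is the $\widehat H/H$-invariant part of $\Q_{T_m}[\dim T_m]\boxtimes\mathcal F_H$.

Let $V(\mathcal F_H)$ be the cohomology in degree $0$ of the stalk of $\mathcal F_H$ at the origin. It is the multiplicity space of the skyscraper sheaf in $\mathcal F_H$. The group $\pi_0N(H)$ acts on it by Lemma~\ref{lem:orient}.

\begin{Lemma}\label{lem:decomp}
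We have an $A$-equivariant isomorphism
\[
 \mathcal F\cong\bigoplus_{H\in\mathcal H_\zeta}
 \bigl(\kappa_{H*}IC(\widetilde S_H)\otimes V(\mathcal F_H)\bigr)^{W_H}.
\]
\end{Lemma}

\begin{proof}
Let $\mathcal F'$ be the sum of the simple summands of $\mathcal F$ whose support has its generic point in $S_H$. In the chart \eqref{eq:slice}, the stratum $S_H$ is the image of $T_m\times\{0\}$. So $\mathcal F'$ is there the invariant part of $\Q_{T_m}[\dim T_m]\otimes V(\mathcal F_H)$.

Hence $\mathcal F'|_{S_H}$ descends from a $W_H$-equivariant local system with fiber $V(\mathcal F_H)$ on the orbifold $\widetilde S_H$. Scaling deforms a change of chart to its linear part, and connected groups act trivially on $V(\mathcal F_H)$. This local system is therefore associated with the family of Lemma~\ref{lem:orient}. It is constant, with the stated action of $\pi_0N(H)$.

Finally, the intermediate extension commutes with the finite morphism $\kappa_H$ and with taking $W_H$-invariants.
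\end{proof}

\subsection{The main theorem}

For $g\in\pi_0N(H)$, choose a representative of finite order of its image in $\pi_0\Aut(H,\bN_H)$, and adjoin it to $H$. This gives a datum with identity component $H$. In this way $B(H,\bN_H)(g)$, $r(H,\bN_H)(g)$ and $P_\zeta(H,\bN_H)(g)$ are defined. The first two are given by \eqref{eq:B} and \eqref{eq:r}.

\begin{Theorem}\label{thm:main}
Let $(K,\bM)$ be a datum and $\zeta$ a character of $K$.

\textup{(1)} The groups $IH^*(\M_\zeta)$ vanish in odd degrees and are of Tate type. The stalk of $IC(\M_\zeta)[-2d]$ at a point with stabilizer $\widehat H$ is $IH^*(\M_0(H,\bN_H))^{\widehat H/H}$.

\textup{(2)} For $a\in A$ we have
\begin{equation}\label{eq:rec1}
 P_\zeta(K,\bM)(a)=B(K,\bM)(a)-\sum_{H\ne1}\ \Av_{g\in\pi_0N(H),\ g\mapsto a}
 P_H(g)\cdot B(H,\bN_H)(g)\big|_{q=0},
\end{equation}
where $H$ runs over the classes in $\mathcal H_\zeta$ fixed by $a$. For $g\in\pi_0N(H)$ we have
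\begin{equation}\label{eq:rec2}
 P_H(g)=P_\zeta(K_H,\bM^H)(g)-\sum_{H'}\ \Av_{g'\in\pi_0(N(H)\cap N(H')),\ g'\mapsto g}P_{H'}(g').
\end{equation}
Here $H'$ runs over the $N(H)^\circ$-conjugacy classes, fixed by $g$, of subgroups $H'\supsetneq H$ which represent an element of $\mathcal H_\zeta$ and satisfy $N_{H'}(H)^\circ=H$ and $d_{H'}=d_H$. These two identities and \eqref{eq:B} determine $P_\zeta(K,\bM)$ in finitely many steps.

\textup{(3)} The complex $\pi_*IC(\M_\zeta)$ is perverse, and
\[
 \pi_*IC(\M_\zeta)\cong\bigoplus_{H\in\mathcal H_0}
 \bigl(\kappa_{H*}IC(\widetilde S_H)\otimes V_{H,\zeta}\bigr)^{W_H},
\]
where the strata are those of $\M_0$. The character of $V_{H,\zeta}$ is the constant term of $P_\zeta(H,\bN_H)$.
\end{Theorem}

\begin{proof}
By Theorem~\ref{thm:BPS}(2), the sheaf $\B_\zeta$ has the local models $\B_0(H,\bN_H)$. The character of $V(\B_0(H,\bN_H))$ is the constant term of $B(H,\bN_H)$. We apply Lemma~\ref{lem:decomp}, in which the summand for $H=1$ is $IC(\M_\zeta)$. By Proposition~\ref{prop:push} we have $H^*(\M_\zeta,\B_\zeta)=H^*(\M_0,\B_0)$. The first assertion of (1) now follows from Theorem~\ref{thm:count}, and the second from \eqref{eq:slice}. Taking the trace of $a$ gives \eqref{eq:rec1}.

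To prove \eqref{eq:rec2}, stratify $\M^{\mathrm s}_\zeta(K_H,\bM^H)$ by the identity component $H'\supset H$ of the stabilizer in $K$, taken up to $N(H)^\circ$-conjugacy. Finiteness of the stabilizer in $K_H$ means $N_{H'}(H)^\circ=H$. The identity component of the centralizer of $H'$ lies in $N(H)^\circ$ and maps onto $K_{H'}^\circ$. So we have a finite morphism
\[
 \M_\zeta(K_{H'},\bM^{H'})\to\M_\zeta(K_H,\bM^H),
\]
which identifies the stratum for $H'$ with the quotient of $\widetilde S_{H'}$ by $\pi_0(N(H)^\circ\cap N(H'))$. This stratum has pure dimension $2d_{H'}$. Hence the closures of the strata with $d_{H'}=d_H$ partition the set of irreducible components. Intersection cohomology is the direct sum over irreducible components, and \eqref{eq:rec2} follows.

Since $\dim K_H<\dim K$ for $H\ne1$, the polynomials $P_\zeta(K_H,\bM^H)$ are known by induction on $\dim K$. Then \eqref{eq:rec2} gives $P_H$ by descending induction on $\dim H$, and \eqref{eq:rec1} gives $P_\zeta(K,\bM)$.

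For (3), note that $\pi_*IC(\M_\zeta)$ is a direct summand of $\pi_*\B_\zeta=\B_0$. It is therefore semisimple and perverse. The chart \eqref{eq:slice} is compatible with partial resolutions, so the local models are the sheaves $\pi_*IC(\M_\zeta(H,\bN_H))$. We apply Lemma~\ref{lem:decomp} again.
\end{proof}

\begin{Remarks}\label{rem:list}
(1) One does not have to know in advance which strata are nonempty. We may replace $\mathcal H_\zeta$ by any larger finite $A$-stable set of classes of connected reductive subgroups of $\Ker\zeta$ for which \eqref{eq:stab} defines a symplectic module $\bN_H$. The proof of \eqref{eq:rec2} is unchanged, and it returns $P_H=0$ for a superfluous $H$. The stabilizers for $(K_H,\bM^H)$ have identity components $N_{H'}(H)^\circ/H$, so they are determined by those for $(K,\bM)$.

(2) The coefficient of $q^d$ in $P_\zeta(K,\bM)(1)$ is the number of connected components of $\M^{\mathrm s}_\zeta$. In particular, the recursion decides whether $\M^{\mathrm s}_\zeta$ is empty.
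\end{Remarks}

\subsection{A formula of Weyl--Kac type}

The coefficients $B(H,\bN_H)|_{q=0}$ in \eqref{eq:rec1} are the analogs of weight multiplicities. Multiplication by the Weyl denominator should replace them by much smaller numbers. This leads us to define
\[
 \Omega(K,\bM)=\Bigl\langle\frac{B_\z(w)}{\det(-w\mid\z)}\Bigr\rangle,
 \qquad c(K,\bM)=r(K,\bM)\big|_{q=0}.
\]
The first expression is given in closed form by \eqref{eq:B} and \eqref{eq:r}. By \eqref{eq:B}, the function $r$ is regular at $q=0$, and $c$ is also the constant term of $\Omega$.

\begin{Theorem}\label{thm:WK}
With the sum taken as in \eqref{eq:rec1}, we have
\[
 P_\zeta(K,\bM)(a)=\Omega(K,\bM)(a)-\sum_{H\ne1}\ \Av_{g\mapsto a}P_H(g)\,c(H,\bN_H)(g).
\]
\end{Theorem}

\begin{proof}
For $k\ge0$ consider the semisimple perverse sheaf
\[
 \mathcal O^k_\zeta(K,\bM)=\Bigl(\bigoplus_{\dim\z=k}
 \iota_{\z*}\B_\zeta(K_\z,\bM^\z)\otimes\varepsilon_\z\otimes\det\z\Bigr)^W
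\]
on $\M_\zeta$, where only the flats on which $\zeta$ vanishes occur. We claim that its local models are the sheaves $\mathcal O^k_0(H,\bN_H)$.

Take a point with stabilizer $\widehat H$. Pairs consisting of a flat $\z$ and a preimage of this point under $\iota_\z$, taken modulo $W$, correspond to $\widehat H$-conjugacy classes of tori $Z\subset H$ whose Lie algebra is conjugate to a flat of $(K,\bM)$. Up to a trivial summand, the slice at such a preimage is $(Z_H(Z)/Z,\bN_H^Z)$. Its BPS sheaf vanishes unless $\operatorname{Lie}Z$ is a flat of $(H,\bN_H)$.

Conversely, suppose $\operatorname{Lie}Z$ is a flat of $(H,\bN_H)$. Let $Z'\supset Z$ be the torus of the smallest flat of $(K,\bM)$ containing it. Then $Z'$ is central in $Z_{K^\circ}(Z)$ and acts trivially on $\bM^Z$. It therefore lies in $H$, is central in $Z_H(Z)$, and acts trivially on $\bN_H^Z$. Hence $Z'=Z$.

The signs $\varepsilon_\z$ for $\bM$ and for $\bN_H$ agree by \eqref{eq:stab}, because $\mathfrak q$ is self-dual and so $\mathfrak q\oplus\mathfrak q^*$ contributes a square to $\Pi_\z$. The claim now follows from Theorem~\ref{thm:BPS}(2).

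Apply Lemma~\ref{lem:decomp} to each $\mathcal O^k_\zeta$ and take the alternating sum of traces. By Proposition~\ref{prop:push} we obtain the asserted identity, where in $\Omega(K,\bM)$ the sum is restricted to the flats on which $\zeta$ vanishes. This restriction is understood in the statement when $\zeta\neq0$. For $\zeta=0$ it is vacuous.
\end{proof}

\begin{Corollary}\label{cor:large}
Suppose that $\bM$ contains $(E\oplus E^*)^{\oplus k}$, where $E$ is a representation with finite kernel and $k>2\dim K$. Then $P_0(K,\bM)=\Omega(K,\bM)$.
\end{Corollary}

\begin{proof}
Let $H\ne1$, and let $n\in\operatorname{Lie}H$ be nilpotent. Since $E/E^H\ne0$, the isomorphism \eqref{eq:stab} shows that the kernel of $n$ on $\bN_H$ has dimension at least $2k-2\dim K$. Every term of \eqref{eq:r} for $(H,\bN_H)$ therefore vanishes at $q=0$ to order at least $k-2\dim K>0$. So $c(H,\bN_H)=0$.
\end{proof}

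\begin{Remarks}
(1) For a framed quiver without edge loops, the generating function of $c$ over all dimension vectors is the numerator of the Weyl--Kac character formula. This follows from \cite{Hausel} and Nakajima's construction of integrable representations, and it explains our terminology.

(2) Some hypothesis is needed in Corollary~\ref{cor:large}. For $K=\SL_2$ and $\bM=(S^k\C^2)^{\oplus2}$ with $k\ge1$, formula \eqref{eq:r} gives $r=1+q^k/(q^2-1)$. Thus $c=1$, however large $k$ is.
\end{Remarks}

\section{Instantons for classical groups}

Let $\Gamma\subset\SL_2(\C)$ be a finite nonabelian subgroup. Let $\{\rho_i\}_{i\in I}$ be its irreducible representations, $i\mapsto i^*$ the duality, $\mathbf C$ the affine Cartan matrix, and $\delta=(\dim\rho_i)_i$. We write $i\sim j$ for adjacency in the McKay graph, which is a tree.

Let $G$ be $\SO(N)$ or $\Sp(N)$. A homomorphism $\Gamma\to G$ makes $\C^N$ a $\Gamma$-module $\bigoplus W_i\otimes\rho_i$. Let $V=\bigoplus V_i\otimes\rho_i$ be a $\Gamma$-module with an invariant form, which is symplectic if $G=\SO(N)$ and symmetric if $G=\Sp(N)$. Put $\bv=(v_i)=(\dim V_i)$ and $\bw=(w_i)=(\dim W_i)$.

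Let $K$ be the group of $\Gamma$-linear isometries of $V$. It has a factor $\Or(V_i)$ or $\Sp(V_i)$ for each $i=i^*$, and a factor $\GL(V_i)$ for each pair $i\ne i^*$. Adjacent self-dual vertices have opposite types. Writing $\mathfrak p(V)$ for the space of self-adjoint endomorphisms, we put
\[
 \bM=\bigl(\mathfrak p(V)\otimes\C^2\oplus\operatorname{Hom}(\C^N,V)\bigr)^\Gamma .
\]
By the ADHM description (see \cite{Na-classical}), the closed $K$-orbits in $\mu^{-1}(0)$ with trivial stabilizer parametrize the $\Gamma$-equivariant framed $G$-instantons on $\mathbb R^4$ with invariants $\bv$, $\bw$. The fiber of such an instanton at the origin has multiplicities $\bw-\mathbf C\bv$, so we assume that this vector is nonnegative. The \emph{Uhlenbeck space} $\mathcal U(\bv,\bw)$ is the closure of this locus in $\M_0/A$.

To write \eqref{eq:r} explicitly we need some notation. For a partition $\lambda$, let $m_k(\lambda)$ be the multiplicity of $k$, $l(\lambda)$ the number of parts, and $o(\lambda)$ the number of odd parts. Put $(\lambda,\lambda')=\sum_{k,k'}\min(k,k')m_k(\lambda)m_{k'}(\lambda')$ and $(t)_m=(1-t)\cdots(1-t^m)$.

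Nilpotent $K$-orbits correspond to collections of partitions $\lambda^i=\lambda^{i^*}$ of $v_i$, subject to the usual parity conditions at the self-dual vertices. The group $R_n$ is a product of groups $R_{i,k}$ acting on spaces of dimension $m=m_k(\lambda^i)$, one for each $k$ and each $i$ modulo duality. The group $R_{i,k}$ is general linear if $i\ne i^*$. If $i=i^*$, it has the type of $V_i$ for odd $k$ and the opposite type for even $k$.

Let $\chi=\prod\det_i^{\chi_i}$ be a character of $A$, with $\chi_i=0$ unless $V_i$ is orthogonal. We set
\[
 e_{i,k}=\chi_i+w_i+\sum_{j\sim i}\sum_{k'}\min(k,k')m_{k'}(\lambda^j),
\]
\[
 \phi_{i,k}=\begin{cases}
 1/(q^{-1})_m & \text{if }R_{i,k}=\GL(m),\\
 1/(q^{-2})_{\lfloor m/2\rfloor} & \text{if }R_{i,k}=\Sp(m),\text{ or if }R_{i,k}=\Or(m)\text{ and }e_{i,k}\text{ is even},\\
 q^{-m/2}/(q^{-2})_{m/2} & \text{if }R_{i,k}=\Or(m),\ e_{i,k}\text{ is odd and }m\text{ is even},\\
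 0 & \text{if }R_{i,k}=\Or(m)\text{ and }e_{i,k},\ m\text{ are odd}.
 \end{cases}
\]
Finally, let $\sigma_i$ be $1$, $-1$ or $0$ according as the factor of $K$ at $i$ is orthogonal, symplectic or general linear.

\begin{Theorem}\label{thm:inst}
\textup{(1)} The odd intersection cohomology of $\mathcal U(\bv,\bw)$ vanishes, and
\[
 \sum_k\dim IH^{2k}(\mathcal U(\bv,\bw))\,q^{d-k}=\Av_{a\in A}P_0(K,\bM)(a).
\]

\textup{(2)} The right hand side is determined by Theorem~\textup{\ref{thm:main}}. The subgroups $H$ to be used are the identity components of the products of classical groups attached to the decompositions
\[
 \bv=\bv^0+\sum_i u_i\mathbf e_i+(n_1+\dots+n_s)\delta,\qquad \bv^0\ge0 .
\]
Here the factor of size $u_i=u_{i^*}$ has the same type as the factor of $K$ at $i$, and the factor of size $n_j$ has the type of $V$.

\textup{(3)} The multiplicity of $\chi$ in $r(K,\bM)$ is
\[
 \sum_{(\lambda^i)}q^{E(\lambda)/2}\prod_{i\in I/*}\prod_k\phi_{i,k},
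 \qquad
 E(\lambda)=\sum_{\{i,j\}:\,i\sim j}(\lambda^i,\lambda^j)
 +\sum_{i\in I}\bigl(w_il(\lambda^i)-(\lambda^i,\lambda^i)+\sigma_io(\lambda^i)\bigr).
\]
\end{Theorem}

\begin{proof}
A closed orbit in $\mu^{-1}(0)$ is a semisimple module for the framed McKay quiver. As in \cite[\S3.2]{Na-branch}, it is a direct sum of a simple framed module, of the vertex modules $S_i$, and of modules of dimension $\delta$ attached to free $\Gamma$-orbits in $\C^2$. The last ones are self-dual of orthogonal type. The stabilizer is the product of the isometry groups of the multiplicity spaces. Together with Remarks~\ref{rem:list}(1), this proves (2).

For (1) it is enough to show that points with trivial stabilizer in $K$ are dense in $\M_0^{\mathrm s}$. Suppose that the stabilizer of a closed orbit is finite. Then the unframed summands are pairwise distinct and self-dual, and each contributes a factor $\Or(1)$. We must show that this group acts faithfully on the slice.

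An element acting trivially takes the same value on any two summands which are joined in the local quiver of \cite[\S2.7]{Na-branch}. It is $1$ on the framed summand, and hence on every summand of dimension $\delta$. Suppose that it is $-1$ on some $S_j$. Orthogonal vertices are not adjacent, so $S_j$ is then joined to no other summand. This forces $(\bw-\mathbf C\bv)_j=-2$, contrary to our assumption. Thus $\mathcal U(\bv,\bw)$ is the quotient of the closure of $\M_0^{\mathrm s}$ by $A$, and (1) follows.

For (3), note that $\bM$ has a summand $V_i\otimes V_j$ for each edge between self-dual vertices, and a summand $T^*\operatorname{Hom}(V_i,V_j)$ for each pair of edges exchanged by duality. The framing contributes in the same way. Hence
\[
 \dim\Ker n=\sum_{\{i,j\}:\,i\sim j}(\lambda^i,\lambda^j)+\sum_iw_il(\lambda^i),\qquad
 2\dim Z_K(n)=\sum_i\bigl((\lambda^i,\lambda^i)-\sigma_io(\lambda^i)\bigr).
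\]
The restriction of $\chi\cdot\det(\,\cdot\mid\Ker n)$ to an orthogonal factor $R_{i,k}$ is $\det^{e_{i,k}}$. By Molien's formula, the average in \eqref{eq:r} becomes the Hilbert series in $q^{-1}$ of the polynomials on $\operatorname{Lie}R_n$ which transform by this character. For $\Or(m)$, the polynomials transforming by $\det$ are the invariant multiples of the Pfaffian if $m$ is even, and there are none if $m$ is odd. This gives the factors $\phi_{i,k}$.
\end{proof}

\begin{Example}
Let $V_i$ be symplectic of dimension $2$, let all other $V_j$ vanish, and put $l=w_i\ge5$. Then $K=\Sp(2)$, $\bM=\C^2\otimes\C^l$, and $\mathcal U(\bv,\bw)$ is the closure of the minimal nilpotent orbit of $\mathfrak{so}(l)$. The flats are $0$ and $\ft$, and $\varepsilon_\ft(-1)=(-1)^l$. We find
\[
 r=\frac{q^{l-1}}{q^2-1}+\frac{1+(-1)^l}2\,q^{l/2-1},\qquad
 B=r-\frac12\Bigl(\frac1{q-1}+\frac{(-1)^l}{q+1}\Bigr).
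\]
The only nontrivial $H$ is $K$, so \eqref{eq:rec1} removes the constant term of $B$. The result is $q+q^3+\dots+q^{l-3}+q^{l/2-1}$ for even $l$, and $q^2+q^4+\dots+q^{l-3}$ for odd $l$. These agree with the known stalks. For even $l$ the powers of $q$ are the exponents of $\mathfrak{so}(l)$.
\end{Example}

\begin{thebibliography}{99}
\bibitem{BM} W.~Borho, R.~MacPherson, Partial resolutions of nilpotent varieties, \emph{Ast\'erisque} 101--102 (1983).
\bibitem{BF} A.~Braverman, M.~Finkelberg, Pursuing the double affine Grassmannian I, \emph{Duke Math. J.} 152 (2010).
\bibitem{BDIKP} C.~Bu, B.~Davison, A.~Ib\'a\~nez N\'u\~nez, T.~Kinjo, T.~P\u adurariu, Cohomology of symmetric stacks, preprint, 2025.
\bibitem{DHS} B.~Davison, L.~Hennecart, S.~Schlegel Mejia, BPS algebras and generalised Kac--Moody algebras from 2-Calabi--Yau categories, preprint, 2023.
\bibitem{Hausel} T.~Hausel, Kac's conjecture from Nakajima quiver varieties, \emph{Invent. Math.} 181 (2010).
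\bibitem{Hen} L.~Hennecart, Cohomological integrality for symmetric quotient stacks, preprint, 2024.
\bibitem{HK} L.~Hennecart, T.~Kinjo, The BPS decomposition theorem, preprint, 2025.
\bibitem{Hua} J.~Hua, Counting representations of quivers over finite fields, \emph{J. Algebra} 226 (2000).
\bibitem{Katz} N.~Katz, appendix to T.~Hausel, F.~Rodriguez-Villegas, Mixed Hodge polynomials of character varieties, \emph{Invent. Math.} 174 (2008).
\bibitem{Kinjo} T.~Kinjo, Decomposition theorem for good moduli morphisms, preprint, 2024.
\bibitem{Li} Y.~Li, Quiver varieties and symmetric pairs, \emph{Represent. Theory} 23 (2019).
\bibitem{Losev} I.~Losev, Symplectic slices for actions of reductive groups, \emph{Sb. Math.} 197 (2006).
\bibitem{Luna} D.~Luna, Adh\'erences d'orbite et invariants, \emph{Invent. Math.} 29 (1975).
\bibitem{Na-qaff} H.~Nakajima, Quiver varieties and $t$-analogs of $q$-characters of quantum affine algebras, \emph{Ann. of Math.} 160 (2004).
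\bibitem{Na-branch} H.~Nakajima, Quiver varieties and branching, \emph{SIGMA} 5 (2009), 003.
\bibitem{Na-classical} H.~Nakajima, Instantons on ALE spaces for classical groups, preprint, 2018.
\bibitem{PW} N.~Proudfoot, B.~Webster, Intersection cohomology of hypertoric varieties, \emph{J. Algebraic Geom.} 16 (2007).
\bibitem{Shoji} T.~Shoji, Green functions of reductive groups over a finite field, \emph{Proc. Sympos. Pure Math.} 47 (1987).
\end{thebibliography}

\end{document}
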